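\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title[Undecidability of Hamiltonian isotopy]{Undecidability of Hamiltonian isotopy for Lagrangian tori in closed $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a closed simply connected symplectic $4$-manifold in which the Hamiltonian isotopy problem for Lagrangian tori is algorithmically unsolvable. The tori involved are all Lagrangian isotopic to a product torus in a Darboux ball and have the same area and Maslov classes. They are displaceable, so their Floer cohomology vanishes. We distinguish them by the way they link closed holomorphic tori of least area. The word problem of any finitely presented group can be encoded in this way.
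\end{abstract}

\maketitle

\section{Introduction}

Two Lagrangian tori in a closed symplectic $4$-manifold $X$ can be compared at four levels.
\begin{itemize}
\item They are \emph{smoothly isotopic} if a path of embedded tori joins them.
\item They are \emph{Lagrangian isotopic} if the tori in the path can be taken Lagrangian.
\item They are \emph{Hamiltonian isotopic} if a Hamiltonian diffeomorphism of $X$ carries one to the other.
\item They are \emph{symplectically equivalent} if some symplectomorphism of $X$ does so.
\end{itemize}
The third relation implies the other three. Classifying tori up to these relations is a central case of the Lagrangian knot problem of Eliashberg and Polterovich \cite{EP}.

In \cite{Vid}, Vidussi finds infinitely many homologous Lagrangian tori in a knot surgery manifold that are not smoothly isotopic, and Fintushel and Stern \cite{FS} separate such tori by an integer invariant. In \cite{Kn}, Knapp shows that the smooth theory does not tell the whole story. His tori lie in closed simply connected link surgery manifolds and are Lagrangian isotopic, and the Floer cohomology of a pair obstructs a Hamiltonian isotopy.

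In \cite{Ch} and \cite{EP}, Lagrangian isotopic tori in $\R^4$ are told apart by displacement energy and by counting holomorphic discs. These methods have since produced large families of tori in closed $4$-manifolds \cite{Via,BHS}. In the other direction, Dimitroglou Rizell, Goodman and Ivrii \cite{DGI} prove that $\R^4$, $\C P^2$ and $S^2\times S^2$ each contain a single Lagrangian isotopy class of tori. This leaves the problem of describing the Hamiltonian classes inside one Lagrangian isotopy class; see \cite{BCL,LZ} for recent work.

We show that in general this problem has no algorithmic solution. Given a finitely presented group $H$, we construct a closed simply connected symplectic $4$-manifold and a Lagrangian torus $K_w$ in it for each word $w$ in the generators of $H$. The tori are displaceable, and all are Lagrangian isotopic to a product torus in a Darboux ball. Our main result, Theorem~\ref{thm:main}, is that $K_w$ is Hamiltonian isotopic to $K_1$ if and only if $w=1$ in $H$, and that the same holds for symplectic equivalence. Undecidability results for Stein manifolds of high dimension are due to Seidel \cite{Se} and McLean \cite{McL}. Here the dimension is four, the manifold is closed and fixed, and no smooth invariant distinguishes the objects.

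Each torus is a thin tube around a loop. The manifold contains a holomorphic torus $T_0$ of least area which persists under deformations of the almost complex structure. When the meridian disc of the tube has the same area as $T_0$, we show that the holomorphic torus cannot pass through the tube. The class of the loop in $\pi_1(X\setminus T_0)$ then becomes a symplectic invariant. The manifold is a variant of Gompf's \cite{Go}, the neck stretching is set up as in \cite{DGI}, and the isotopies follow the pattern of Mihailova's subgroup of a product of free groups \cite{Mi}. The method needs the tube to keep its area, so it gives no such result for Lagrangian isotopy.

\section{Construction}\label{sec:construct}

Throughout, $D(a)\subset\C$ is the closed round disc of area $a$ about the origin. Fix a nontrivial finitely presented group $G$ and an element $\mu\in G$ such that
\begin{equation}\label{eq:star}
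\mu\text{ is a commutator, has finite order, and normally generates }G.
\end{equation}

We begin with the manifold. Take a rectangle in the torus $\R^2/\Z^2$, which has coordinates $t_1,t_2$. Attach $2g$ immersed bands along whose cores $t_1$ increases. They leave the right side in the order $a_1,b_1,\dots,a_g,b_g$ from the bottom, and reach the left side in the order $b_1,a_1,\dots,b_g,a_g$. The result is an immersed surface $\Sigma^\circ$ of genus $g$ with one boundary component. The boundary word is $\partial_1$, where
\[
\partial_i=a_ib_i^{-1}\,\partial_{i+1}\,a_i^{-1}b_i,\qquad \partial_{g+1}=1 .
\]
Choose $g\ge2$ and an epimorphism $\pi_1(\Sigma^\circ)\to G$ as follows. For $i<g$, send $b_i$ to $1$ and let the $a_i$ run over a symmetric generating set. Send $a_g,b_g$ to elements such that $\partial_g\mapsto\mu$. The boundary then goes to a conjugate of $\mu$. For each generator $e$ there is a positive word $e'$ with $ee'$ in the kernel. Using these words to remove inverses from a presentation, we see that the kernel is normally generated by finitely many nonempty positive words $\rho_1,\dots,\rho_m$.

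Let $\Sigma=\Sigma^\circ\cup\Delta$ with $\Delta$ a disc. Extend the immersion to a smooth map $\Sigma\to\R^2/\Z^2$, and let $\eta_i$ be the pullback of $dt_i$. Orient $\Sigma$ so that $\eta_1\wedge\eta_2>0$ outside the interior of a smaller disc $\Delta'\subset\Int\Delta$. On $T^2\times\Sigma$, with coordinates $x,y\in\R/\Z$ on $T^2$, put
\[
\omega_0=dx\wedge\eta_1-dy\wedge\eta_2,\qquad N=T^2\times\Delta,\qquad N'=T^2\times\Delta' .
\]
The form $\omega_0$ is closed, and it is symplectic outside $\Int N'$.

A positive word is represented by a loop on which $\eta_1>0$. Hence the classes $\rho_1,\dots,\rho_m,y\rho_1$ are represented by disjoint embedded loops in $S^1_y\times\Int\Sigma^\circ$ on which $\eta_1>0$. Their products with $S^1_x$ are disjoint symplectic tori of square zero. Let $X$ be the symplectic sum \cite{Go} of $T^2\times\Sigma$ with a copy of $E(1)$ along each of these tori. We keep the name $\omega_0$ for the resulting form. The complement of a fiber in $E(1)$ is simply connected, so each sum kills the fundamental group of its torus. If $T_0=T^2\times\{\mathrm{pt}\}\subset\Int N$, this gives
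\[
\pi_1(X\setminus T_0)=\pi_1(X\setminus N)=G,\qquad \pi_1(X)=G/\langle\!\langle\mu\rangle\!\rangle=1 .
\]
The boundary of a tubular neighborhood of $T_0$ has finite image in $G$, generated by a conjugate of $\mu$. Write $F=[T_0]$. The class $F$ is primitive because $G$ is perfect. The form $\omega_0$ is exact on $N$, so after adding a small closed form supported away from $N$ we may assume that $[\omega_0]$ is rational.

Next we set up the surface that will carry the Lagrangian tori. Write $G=\Gamma/\langle\!\langle\mathcal R\rangle\!\rangle$ with $\Gamma$ free of finite rank and $\mathcal R$ finite. Embed a wedge of circles representing the generators in $X\setminus N$, and thicken it to a symplectic ribbon. The neighborhood theorem gives a symplectically embedded product
\[
\Omega=P\times D(R)\subset X\setminus N ,
\]
where $P$ is a compact surface with boundary and $\pi_1(P)=\Gamma$. Let $P''\subset\Int P'\subset P'\subset\Int P$ be obtained from $P$ by removing collars. In $\Int P''$ choose a small disc $B$ and, disjoint from it, discs $B'\subset\Int B^+$.

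For each free generator $\xi$, move $B$ once around $\xi$ by a loop of area preserving embeddings. Extend this loop to a Hamiltonian isotopy whose Hamiltonian is supported in $\Int P''\setminus B^+$. Its time one map $\phi_\xi$ is the identity on $B\cup B^+$. Define $\phi_u$ for all $u\in\Gamma$ by $\phi_{uv}=\phi_v\circ\phi_u$. Let $\psi_t$ be the flow of a function that is supported in $B^+$ and equals $1$ on $B'$. It commutes with every $\phi_u$.

Choose smaller discs $B_0\subset\Int B$ and $B_0'\subset\Int B'$. Choose an arc $\delta\subset\Int P''$ from $\partial B'_0$ to $\partial B_0$ that crosses each of $\partial B'$ and $\partial B$ once. Take distinct points $z_1,z_2\in\Int D(R)$ and form the two sheets
\[
\bigl(P'\setminus\Int(B_0\cup B_0')\bigr)\times\{z_i\},\qquad i=1,2 .
\]
Join them by two symplectic bands, one over $B_0$ and one over $B_0'$, attached at the endpoints of $\delta$. This gives a symplectic surface $S\subset\Int\Omega$. For some $a_0>0$ it has a product neighborhood $S\times D(a_0)\subset\Int\Omega$, which we take to be the obvious one along the sheets. Let $\Omega'\subset\Int\Omega$ be a compact set containing this neighborhood in its interior.

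For $u,v\in\Gamma$ and $t\in\R$, let $c^t_{u,v}\subset S$ be the simple closed curve made of $\psi_t\phi_u(\delta)$ in the first sheet, $\phi_v(\delta)$ in the second, and the cores of the two bands. All these curves lie in one compact subset of $\Int S$. Each is essential in $S$, and represents the conjugacy class of $uv^{-1}$ in $\pi_1(\Omega)=\Gamma$.

We now define the symplectic form. Since $F$ is primitive and $H^2(\Omega)=0$, there is a closed integral $2$-form $\zeta$ on $X$ that equals $dx\wedge dy$ on $N$ and vanishes on $\Omega$. Enlarging $\Delta'$ slightly if necessary, choose a form $\sigma\ge0$ of integral $1$ that is supported in $\Delta'$ and is positive wherever $\eta_1\wedge\eta_2\le0$. Set
\[
\omega=\omega_0+\eps\zeta+M\sigma .
\]
Here $1/\eps$ is a large multiple of the denominator of $[\omega_0]$, and $M$ is an integer that is large compared with $1/\eps$. On $N$ we have
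\[
\omega^2=2\,dx\wedge dy\wedge(\eta_1\wedge\eta_2+\eps M\sigma),
\]
and outside $N'$ the form $\omega$ tends to $\omega_0$ as $\eps\to0$. So $\omega$ is symplectic. Its periods lie in $\eps\Z$, and
\[
\omega(F)=\eps,\qquad F\cdot F=c_1(F)=0 .
\]
We shall ask finitely many times that $\eps$ be small. None of these conditions depends on $u$, $v$ or $t$.

The Lagrangian tori are
\[
L^t_{u,v}=c^t_{u,v}\times\partial D(\eps)\subset S\times D(a_0).
\]
Write $\beta$ for the relative class of $\{\mathrm{pt}\}\times D(\eps)$ and $b$ for its boundary, the \emph{meridian}. The class $\beta$ has area $\eps$ and Maslov index $2$. Varying $t$ is a Lagrangian isotopy whose flux is zero on $b$ and is $\pm t$ on a longitude. We may therefore fix $t_0$ so that all classes in $H_2(X,L^{t_0}_{1,1})$ have area in $\eps\Z$. For $u$ in the commutator subgroup $[\Gamma,\Gamma]$, put
\[
L_u=L^{t_0}_{u,1}.
\]
These tori satisfy
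\begin{equation}\label{eq:rational}
\omega\bigl(H_2(X,L_u)\bigr)=\eps\Z .
\end{equation}
To see this, let $\lambda$ be a primitive of the area form of $P$. Each $\phi_u^*\lambda-\lambda$ is exact and each $\phi_u$ fixes $B\cup B'$. So $u\mapsto\int_{\phi_u(\delta)}\lambda-\int_\delta\lambda$ is a homomorphism $\Gamma\to\R$, and it vanishes on $[\Gamma,\Gamma]$. Hence the longitudes of $L_u$ and $L_1$ cobound a chain of area zero in $\Omega$.

\section{Holomorphic Tori and Isotopies}

The first lemma locates the holomorphic curves of least area, and the second concerns discs. The third says that the holomorphic tori cannot cross $L_u$. We use the standard facts on monotonicity, transversality, compactness and positivity of intersections from \cite{MS}.

\begin{lemma}\label{lem:tori}
If $\eps$ is small, there is an $\omega$-compatible $J_0$ on $X$ with the following property. Let $J$ be compatible and equal to $J_0$ outside $\Omega'$. Then every closed $J$-holomorphic curve of area $\eps$ is a regular embedded torus in the class $F$. It lies in $N$ and is isotopic to $T_0$ there. The signed count of these tori is $2-2g$.
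\end{lemma}

\begin{proof}
Fix an $\omega_0$-compatible $J_*$ on $X\setminus\Int N'$ that is $T^2$-invariant over $\Delta$. Choose an $\omega$-compatible $J_0$ that is $T^2$-invariant on $N$ and tends to $J_*$ outside $N'$ as $\eps\to0$. By monotonicity, a closed $J$-curve through a point outside $\Int(N\cup\Omega)$ has area bounded below. The bound is independent of $\eps$ and of the values of $J$ on $N'\cup\Omega'$, and it survives small perturbations. So for small $\eps$ a curve of area $\eps$ lies in $\Int N$ or in $\Int\Omega$. The second case is impossible because $H_2(\Omega)=0$.

Such a curve $T$ is simple and irreducible, since $\eps$ is the least positive period. It has class $F$, and it is not a sphere because $N$ is aspherical. By adjunction it is an embedded torus.

Let $v\ne0$ be a constant vector field on $T^2$. Its flow preserves $J_0$ on $N$. So its normal component along $T$ solves a Cauchy--Riemann type equation on a line bundle of degree $0$, and vanishes either nowhere or identically. The projection $T\to\Delta$ has a critical point, so some such $v$ is tangent to $T$ everywhere. If $v$ has irrational slope, then $T$ is a $T^2$-orbit. Otherwise choose integral coordinates on $T^2$ in which $v$ is a multiple of $\partial_x$. Then $T=S^1_x\times k$ for a knot $k\subset S^1_y\times\Delta$. Because $T$ is symplectic, $k$ is transverse to the kernel of $\iota_{\partial_x}\omega=\eps\,dy+df$, where $f$ is a function on $\Delta$. After the shear $y\mapsto y+f/\eps$, the knot is a closed braid, and it has one strand because $[T]=F$. In both cases $T$ is isotopic to $T_0$ in $N$.

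Now perturb $J_0$ slightly on $\Int N$ to make all tori in the class $F$ regular. By compactness each new torus is $C^1$-close to an old one, so its isotopy class is unchanged.

To count the tori, transplant $(\omega,J_0)|_N$ to $T^2\times\Sigma$. Extend $\omega$ by the formula
\[
dx\wedge\eta_1-dy\wedge\eta_2+\eps\,dx\wedge dy+M\sigma,
\]
and extend $J_0$ so that it stays close to a fixed structure outside $N'$. The same monotonicity argument confines the tori of class $F$ to $N$. Their signed count is therefore the Gromov invariant \cite{Ta} of $F$ in $T^2\times\Sigma$. We can deform the form to a product by adding a large area form from $\Sigma$ and then scaling the $\eta_i$ to zero. For the product the invariant is $\chi(\Sigma)=2-2g$ \cite{IP}.
\end{proof}

\begin{lemma}\label{lem:discs}
Let $\eps$ be small, let $L=L_u$, and let $J$ be any $\omega$-tame almost complex structure. Let $T$ be an embedded $J$-holomorphic torus that is disjoint from $L$ and has $T\cdot\beta=0$. Then $[L]=0$ in $H_2(X\setminus T;\Z/2)$.
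\end{lemma}

\begin{proof}
By \eqref{eq:rational} and Lazzarini's decomposition \cite{La}, holomorphic discs in the class $\beta$ are simple and cannot bubble. For a generic tame structure they form a closed $1$-manifold. The mod $2$ degree with which their boundaries sweep out $L$ does not depend on the structure.

To compute this degree, use a fixed product structure on $S\times D(a_0)$. By monotonicity a disc of area $\eps$ with boundary on $L$ stays in this product. Its projection to $S$ is constant, because the core curve of $L$ is essential in $S$. So the discs are the $\{\mathrm{pt}\}\times D(\eps)$. These are regular, and the degree is $1$.

By positivity of intersections, every $J$-holomorphic disc in the class $\beta$ misses $T$. By compactness the same is true for a generic structure near $J$. The discs for that structure sweep out a mod $2$ chain in $X\setminus T$ whose boundary is homologous to $[L]$ within $L$.
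\end{proof}

For the next lemma, give $L$ a flat metric and write $(q,p)$ for the coordinates on $T^*L$. As in \cite{DGI}, let
\[
J_{\mathrm{st}}\,\partial_{q_i}=-\rho(|p|)\,\partial_{p_i},
\]
where $\rho>0$, $\rho(\tau)=1$ for $\tau\le1$, and $\rho(\tau)=\tau$ for $\tau\ge2$. This structure is compatible with $dp\wedge dq$ and is cylindrical at infinity. Let $U=\{|p|\le r\}$ be a Weinstein neighborhood of $L$, and let $J^n_{\mathrm{st}}$ be the pullback of $J_{\mathrm{st}}$ to $U$ under $p\mapsto np$. Near $\partial U$ it does not depend on $n$ once $n$ is large, and letting $n\to\infty$ stretches the neck around $L$. Put $U_n=\{|p|\le1/n\}$.

\begin{lemma}\label{lem:nocross}
Let $L=L_u$, where $u$ has infinite order in $G$. Let $J^n$ be compatible structures that equal $J^n_{\mathrm{st}}$ on $U$ and converge smoothly outside $U$. Let $T_n\subset X\setminus L$ be embedded $J^n$-holomorphic tori that are isotopic to $T_0$ in $X\setminus L$. Then $T_n\cap U_n=\emptyset$ for all large $n$.
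\end{lemma}

\begin{proof}
Suppose not. By SFT compactness \cite{BEHWZ,CM}, a subsequence converges to a holomorphic building of arithmetic genus one. Its top level lies in $X\setminus L$. Its bottom level lies in $T^*L$ and contains a nonconstant curve meeting $\{|p|\le1\}$. From now on $p$ denotes the rescaled coordinate.

\emph{The shape of the building.} Each nonconstant component of the top level defines a class of positive area in $H_2(X,L)$, and these areas add up to $\eps$. By \eqref{eq:rational} there is exactly one such component $Z$, and it is simple. No closed geodesic of $L$ is nullhomologous. So each connected piece of the building below the top level is attached to $Z$ along at least two orbits. As the genus is one, there is a single such piece, it is attached along two orbits, and both it and $Z$ have genus zero.

The lower levels contain no planes, and each nonconstant curve in them has a positive end. So the lower piece is a chain of cylinders, exactly one of which has two positive ends. That one is the bottom curve $C$. The others join geodesics of equal length and are trivial. Thus the building consists of the two cylinders $Z$ and $C$. They are joined along geodesics in the classes $\pm k\gamma$, where $\gamma\in H_1(L)$ is primitive and $k\ge1$.

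Let $q_\parallel,q_\perp$ be orthonormal coordinates along and across $\gamma$, with dual coordinates $p_\parallel,p_\perp$. On $C$ the function $q_\perp$ is single valued and has a limit at each end. It satisfies $dp_\perp=\rho\,dq_\perp\circ j$. If it were nonconstant, it would have a closed regular level curve, and $p_\perp$ would be strictly monotone along that curve. This is absurd. Hence $C$ is a $k$-fold cover of a cylinder
\[
C_0=\{q_\perp=q_0,\ p_\perp=p_0\},\qquad |p_0|\le1 .
\]

\emph{The multiplicity is one.} Let $\tau$ be the translation invariant trivialization of the contact planes along the geodesics. The relative Chern number $c_\tau$ and the relative self-intersection number $Q_\tau$ both vanish on $C$. Therefore $c_\tau(Z)=c_1(F)=0$ and $Q_\tau(Z)=F\cdot F=0$. The relative adjunction formula \cite{Hu} reads
\[
c_\tau(Z)=\chi(Z)+Q_\tau(Z)-w_1-w_2-2\delta(Z),
\]
where $w_1,w_2$ are the writhes of the two negative ends and $\delta(Z)\ge0$ counts singularities. So $w_1+w_2\le0$.

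The asymptotic operator of a flat geodesic has two eigenfunctions of winding number $0$. One is $\partial_{q_\perp}$, which lies in the kernel. The other is $\partial_{p_\perp}$, which decays at positive ends, as $C_0$ shows when $p_0\ne0$. Winding is monotone in the eigenvalue and takes each value twice \cite{HWZ}. So every eigenfunction that decays at a negative end has winding at least $1$. By Siefring's asymptotic formula \cite{Si}, the difference of any two sheets of an end of $Z$ is governed by such an eigenfunction. This gives $w_i\ge k-1$, and so $k=1$.

Consequently, on any fixed ball bundle in $T^*L$, the torus $T_n$ is for large $n$ a single annulus $C^1$-close to $C_0$. Its core is nonseparating in $T_n$, since both of its ends are attached to $Z$. Fix a geodesic $\ell=\{q_\perp=q_1,\ p=0\}\subset L$ with $q_1\ne q_0$.

\emph{The case $\gamma\ne\pm b$.} Sliding $\ell$ in the $(q_\perp,p_\perp)$ directions carries it, in the complement of $T_n$, to a pushoff of the core of the annulus. So $\ell$ is freely homotopic in $X\setminus T_n$ into the boundary of a tubular neighborhood of $T_n$. Since $T_n$ is isotopic to $T_0$ in $X\setminus L$, the class of $\ell$ has finite order in $\pi_1(X\setminus T_0)=G$. But that class is conjugate to $u^j$ for some $j\ne0$, a contradiction.

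\emph{The case $\gamma=\pm b$.} The Lagrangian tori $L_\pm=\{p_\parallel=0,\ p_\perp=\pm2\}$ are disjoint from $T_n$. We have $T_n\cdot\beta=T_0\cdot\beta=0$, and the annuli swept out by moving $\ell$ to $L_\pm$ miss $T_n$. So $T_n$ also has zero intersection with the classes obtained by transporting $\beta$ to $L_\pm$.

We now use Fukaya's trick \cite{Fu}. Let $f_\pm$ be a compactly supported diffeomorphism of the $p$-plane that takes $0$ to $(p_\parallel,p_\perp)=(0,\pm2)$ and has derivative close to the identity. For large $n$ it defines a diffeomorphism of $X$ that is supported in $U$ and carries $L$ to $L_\pm$. The pullback of $J^n$ is still tamed by $\omega$, because $df_\pm$ and its inverse have positive definite symmetric parts. Lemma~\ref{lem:discs}, applied to this pullback, shows that $L_+$ and $L_-$ bound mod $2$ chains in $X\setminus T_n$.

Add to these chains the hypersurface $\{p_\parallel=0,\ |p_\perp|\le2\}$. We obtain a mod $2$ three-cycle in $X$ that meets $T_n$ transversely in one nonseparating circle. This contradicts $H_3(X;\Z/2)=0$.
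\end{proof}

\begin{theorem}\label{thm:invariant}
Let $u,u'\in[\Gamma,\Gamma]$, and suppose that $u$ has infinite order in $G$. If $L_u$ and $L_{u'}$ are symplectically equivalent, then some automorphism of $G$ takes $u'$ to $u$ or to $u^{-1}$.
\end{theorem}

\begin{corollary}\label{cor:invariant}
If $u$ has infinite order in $G$, then $L_u$ is not symplectically equivalent to $L_1$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:invariant}]
Write $L=L_u$ and $L'=L_{u'}$, and let $\varphi$ be a symplectomorphism with $\varphi(L')=L$. Choose the Weinstein neighborhood $U$ inside the interior of $\Omega'\cap\varphi(\Omega')$. Choose a path $I_s$, $0\le s\le1$, of compatible structures on $X\setminus\Int U$ that equal the cylindrical structure near $\partial U$. We require that $I_0=J_0$ outside $\Omega'$ and that $I_1=\varphi_*J_0$ outside $\varphi(\Omega')$. Extend $I_s$ over $U$ by $J^n_{\mathrm{st}}$. Then Lemma~\ref{lem:tori} applies to $I_0$ and to $\varphi^*I_1$, for every large $n$.

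Perturb the path generically, outside $U$ and for $0<s<1$, by an amount that tends to zero as $n\to\infty$. Call the result $I^n_s$. Curves in the class $F$ are simple and irreducible. Spheres in this class have index $-2$, so they do not occur along the path. By adjunction and compactness, the pairs $(s,T)$ with $T$ an $I^n_s$-holomorphic torus in the class $F$ form a compact oriented $1$-manifold $\mathcal M$, and all these tori are embedded.

Let $\mathcal M_0\subset\mathcal M$ consist of the pairs for which $T$ is disjoint from $L$ and isotopic to $T_0$ in $X\setminus L$. This subset is open. For large $n$ all its tori avoid $U_n$; otherwise a sequence of exceptions, with $s$ converging, would contradict Lemma~\ref{lem:nocross}. So $\mathcal M_0$ is also closed. At $s=0$ it contains every torus, and their signed count is $2-2g\ne0$. It therefore contains a torus $T$ at $s=1$.

By Lemma~\ref{lem:tori}, the torus $\varphi^{-1}(T)$ is isotopic to $T_0$ in $N$, and hence in $X\setminus L'$. Composing $\varphi$ with the two ambient isotopies gives a diffeomorphism of $X$ that preserves $T_0$ and takes $L'$ to $L$. It induces an automorphism of $G=\pi_1(X\setminus T_0)$. This carries the image $\langle u'\rangle$ of $\pi_1(L')$ onto a conjugate of the infinite cyclic group $\langle u\rangle$.
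\end{proof}

We turn to the existence of isotopies. Let $I$ be an interval or a circle, regarded as the zero section in $T^*I\times\C$. A \emph{thickening} of an embedded curve in $X$ is a germ $e$ along $I$ of a symplectic embedding of $T^*I\times\C$ that sends $I$ to the curve. For small $a$, its \emph{tube} of area $a$ is the Lagrangian $e(I\times\partial D(a))$.

\begin{lemma}\label{lem:tubes}
Let $e_0,e_1$ be thickenings of curves that are homotopic in an open set $V\subset X$. In the case of arcs, assume that $e_0=e_1$ near the ends and that the homotopy fixes the ends. Then for all small $a$ the tubes of area $a$ are Lagrangian isotopic in $V$, relative to their ends. The bound on $a$ is uniform under small smooth changes of the symplectic form that are supported away from the two curves.
\end{lemma}

\begin{proof}
Homotopic curves in a $4$-manifold are isotopic, and every curve is isotropic. The derivative of a thickening along $I$ is a symplectic frame whose first vector is the velocity. At each point the space of such frames retracts onto the circle of rotations of $\C$. So the frames of $e_0$ and $e_1$ become homotopic along the isotopy once we compose $e_1$ with the symplectic map
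\[
(q,p,z)\longmapsto\bigl(q,\ p-\tfrac12\theta'(q)|z|^2,\ e^{i\theta(q)}z\bigr)
\]
for a suitable $\theta\colon I\to\R/2\pi\Z$, equal to zero near the ends. Weinstein's isotropic neighborhood theorem with parameters then gives a path of thickenings. By compactness they are all defined on one neighborhood of $I$, and the symplectic form may be included among the parameters. Finally, the displayed map changes the tube only by moving $I$ to the graph of $-a\,d\theta/2\pi$. Scaling this $1$-form to zero undoes the change through Lagrangians.
\end{proof}

\begin{theorem}\label{thm:isotopy}
Let $\eps$ be small.
\begin{enumerate}
\item Each $L_u$ is Hamiltonian displaceable, and is Lagrangian isotopic to a product torus in a Darboux ball. There is an isomorphism $H_2(X,L_u)\cong H_2(X,L_1)$ that is the identity on $H_2(X)$ and preserves area and Maslov index.
\item If $w,w',s\in\Gamma$ and $w=w'$ in $G$, then $L_{[w,s]}$ and $L_{[w',s]}$ are Hamiltonian isotopic.
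\end{enumerate}
\end{theorem}

\begin{proof}
(1) To displace $L_u$, displace $\partial D(\eps)$ in $D(a_0)$ and cut off the Hamiltonian near $\partial S$. For the isotopy, first shrink the meridian and then apply Lemma~\ref{lem:tubes} with $V=X$, which is simply connected. Since $L_u$ is nullhomologous, $H_2(X,L_u)=H_2(X)\oplus\Z\beta\oplus\Z\beta'$ for some class $\beta'$. By \eqref{eq:rational}, we can add multiples of $\beta$ and $F$ to $\beta'$ so that its Maslov index and area both vanish.

(2) Write $\sim$ for Hamiltonian isotopy. Let $\xi$ be a generator. Multiply the Hamiltonian of $\phi_\xi$ by a cutoff function on $D(R)$ that equals $1$ near the projection of $S\times D(a_0)$. The time one map acts as $\phi_\xi$ on both sheets and fixes both bands. So
\begin{equation}\label{eq:diag}
L^t_{u,v}\sim L^t_{u\xi,v\xi}.
\end{equation}

Next let $r\in\mathcal R$. Multiply the Hamiltonian of $\phi_r$ by a cutoff function on $D(R)$ that equals $1$ near $z_1+D(a_0)$ and $0$ near $z_2+D(a_0)$. Call the time one map $\Phi_r$. Let $\alpha$ be the part of $c^t_{u,v}$ over $B$; this arc does not depend on $u,v,t$. Let $Y=S''\times D(a_0)$, where $S''$ is the part of $S$ over $P''\setminus\Int B$. Then $Y$ contains the rest of every torus, and $\Phi_r(Y)=Y$. The torus $\Phi_r(L^t_{u,v})$ is obtained from $L^t_{ur,v}$ by replacing the tube around $\alpha$ with its image under $\Phi_r$.

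The arcs $\alpha$ and $\Phi_r(\alpha)$ agree near their ends, together with their thickenings. They differ by the loop $r^{\pm1}$, which is contractible in $X\setminus N$. Since $Y$ is a regular neighborhood of a graph, they are also homotopic, relative to their ends, in the complement of $N\cup Y$. Lemma~\ref{lem:tubes} gives a Lagrangian isotopy between their tubes of area $\eps$ in that complement. Only finitely many relators are involved and $\omega=\omega_0$ on $\Omega$, so one small $\eps$ works for all of them.

The flux of this isotopy is zero on $b$. On a longitude it is a function of time that does not depend on $u,v,t$. We cancel it at every moment by varying $t$, which moves the torus only inside $Y$. A Lagrangian isotopy with vanishing flux at all times is Hamiltonian. So there is a constant $\kappa_r$ such that
\begin{equation}\label{eq:rel}
L^t_{u,v}\sim L^{t+\kappa_r}_{ur,v}\qquad\text{for all }u,v,t .
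\end{equation}

For $u_1,u_2\in\Gamma$, the moves \eqref{eq:diag} and \eqref{eq:rel} give
\[
L^t_{u_1u_2,\,1}\sim L^t_{u_1,\,u_2^{-1}}\sim L^{t\pm\kappa_r}_{u_1r^{\pm1},\,u_2^{-1}}\sim L^{t\pm\kappa_r}_{u_1r^{\pm1}u_2,\,1}.
\]
Thus inserting $r^{\pm1}$ anywhere in $u$ preserves the Hamiltonian class, provided we shift $t$ by $\pm\kappa_r$. If $w=w'$ in $G$, finitely many such insertions turn $w$ into $w'$. In $[w,s]=wsw^{-1}s^{-1}$, each insertion in $w$ is matched by the inverse insertion in $w^{-1}$, so the shifts cancel.
\end{proof}

\section{Example}\label{sec:ex}

It remains to choose $G$. The following lemma shows that condition \eqref{eq:star} does not restrict the word problem.

\begin{lemma}\label{lem:group}
For every finitely presented group $H$, there is a pair $(G,\mu)$ satisfying \eqref{eq:star} such that $G$ contains the free product $H*\langle s\rangle$, where $s$ has infinite order.
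\end{lemma}

\begin{proof}
If the $h_i$ generate $H$, then $H*\langle s\rangle$ is generated by the elements $s$ and $h_is$, all of infinite order. For each of these elements, amalgamate a copy of the perfect group $SL_3(\Z)$ by identifying the element with an elementary matrix. The result is a finitely presented perfect group $\Pi$ containing $H*\langle s\rangle$.

Let $G=\Pi^5\rtimes A_5$, and let $\mu$ be a nontrivial commutator in $A_5$. The normal closure of $\mu$ contains $A_5$. It therefore contains $(h,h^{-1},1,1,1)$ and $(h',1,h'^{-1},1,1)$ for all $h,h'\in\Pi$, and hence their commutator $([h,h'],1,1,1,1)$. Since $\Pi$ is perfect, the normal closure is all of $G$.
\end{proof}

Carry out the construction of Section~\ref{sec:construct} for this pair, including $s$ and the generators of $H$ among the generators of $G$. For a word $w$ in the generators of $H$, put
\[
K_w=L_{[w,s]} .
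\]
This torus is given explicitly by the word. It is built from fixed data by applying to the arc $\delta$ a composition of $2|w|+2$ maps from a fixed finite list.

\begin{theorem}\label{thm:main}
For every finitely presented group $H$, there are a closed simply connected symplectic $4$-manifold $X$ and Lagrangian tori $K_w\subset X$, indexed by the words $w$ in the generators of $H$, with the following properties. The tori are displaceable, are Lagrangian isotopic to a product torus in a Darboux ball, and have the same area and Maslov classes. The following are equivalent:
\begin{enumerate}
\item $w=1$ in $H$;
\item $K_w$ is Hamiltonian isotopic to $K_1$;
\item $K_w$ is symplectically equivalent to $K_1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
There is a closed simply connected symplectic $4$-manifold $X$ with tori $K_w$ as above such that no algorithm decides, given $w$, whether $K_w$ is Hamiltonian isotopic to $K_1$. The same holds for symplectic equivalence. The tori $K_w$ fall into infinitely many symplectic equivalence classes.
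\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertions, and the implication from (1) to (2), are Theorem~\ref{thm:isotopy}. Clearly (2) implies (3). If $w\ne1$ in $H$, then $[w,s]$ is cyclically reduced of length four in $H*\langle s\rangle$, so it has infinite order in $G$. Corollary~\ref{cor:invariant} then shows that (3) fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take for $H$ a group with unsolvable word problem \cite{No,Bo}. The first two statements follow at once.

Suppose that there were only finitely many equivalence classes. By Theorem~\ref{thm:invariant}, the nontrivial elements $[w,s]$ would lie in finitely many $\Aut(G)$-orbits. Fix a representative of each. The automorphisms of a finitely presented group can be enumerated, as can the equalities between words. We could therefore enumerate the words $w$ with $[w,s]\ne1$, as well as those with $[w,s]=1$. This would solve the word problem in $H$.
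\end{proof}

\end{document}
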